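\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\oX}{\overline{\mathcal X}}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathsf N}
\newcommand{\kk}{\mathsf k}
\newcommand{\ee}{\mathsf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Scattering at one energy]{On the determination of an asymptotically hyperbolic manifold from its scattering operator at one energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An asymptotically hyperbolic manifold of any dimension $n\geqslant2$ is determined up to isometry by its scattering operator at a single energy, known on an arbitrarily small open part of the boundary at infinity. Every energy interior to the continuous spectrum is allowed. No topological, curvature or analyticity assumption is made. When a potential is present, the only further ambiguity is the conformal gauge.
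\end{abstract}

\maketitle
\tableofcontents

\section{Statements of the main results}

Let $\X$ be the interior of a compact connected smooth manifold $\oX$ of dimension $n\geqslant2$, and let $t$ be a defining function of its nonempty boundary $b\X$. A metric $g$ on $\X$ is \textit{asymptotically hyperbolic} if $t^2g$ is a smooth metric on $\oX$ for which $|dt|=1$ on $b\X$. We denote by $h_0$ the metric that $t^2g$ induces on $b\X$.

For compact manifolds with boundary, Belishev and Kurylev \cite{BK} recover the metric from the Dirichlet-Neumann operators at an interval of energies. Henkin and Michel \cite{HM} begin their study of bordered Riemann surfaces by asking whether one nonzero energy is enough. This article answers the corresponding question for the complete manifolds above, where the measurements are made at infinity.

Let $q\in C^\infty(\oX)$ be real and equal on $b\X$ to a constant $\lambda$, the energy. Put
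\[
L=\Delta_g+q,\qquad \lambda=\tfrac{(n-1)^2}4-\nu^2,\qquad \nu_\pm=\tfrac{n-1}2\pm\nu ,
\]
with $\Delta_g=\operatorname{div}\nabla$. We call $L$ \textit{admissible} in two cases: $\nu\in i\mathbb R\setminus\{0\}$; or $\nu>0$, $2\nu\notin\mathbb Z$ and $L$ has no kernel in $L^2$. Each $f\in C^\infty(b\X)$ then gives a unique solution of $Lu=0$ of the form
\[
u=t^{\nu_-}u_-+t^{\nu_+}u_+,\qquad u_\pm\in C^\infty(\oX),\quad u_-|_{b\X}=f .
\]
The \textit{scattering operator} is $\mathcal Sf=u_+|_{b\X}$; see \cite{JS,GZ}.

Joshi and S\'a Barreto \cite{JS} showed that, outside a discrete set of energies, $\mathcal S$ determines the Taylor series of $g$ at infinity. S\'a Barreto \cite{SB} recovered $(\X,g)$ from all energies, and Hora and S\'a Barreto \cite{HS} did so from a part of the boundary. At one energy, global results have required special structure, such as the Einstein equation \cite{GS} or separation of variables \cite{DKN}.

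In the compact case, smooth surfaces with a potential are treated in \cite{CLT}, and analytic manifolds with a potential in \cite{CLLT}. Smooth metrics at zero energy in dimension $n\geqslant3$ are treated in a recent preprint of OpenAI \cite{OA}, which is the closest earlier work.

\medskip
\noindent\textbf{Main hypothesis.} The operators $L_1,L_2$ on $(\X_1,g_1)$, $(\X_2,g_2)$ are admissible, with the same $\nu$. The two boundaries share a nonempty open set $\Gamma$, on which the metrics $h_0$ agree, and $\mathcal S_1f=\mathcal S_2f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$.

\begin{theorem}\label{T1}
Assume the main hypothesis with $q_1=q_2=\lambda$. If $\lambda<0$, assume also that $4\lambda\neq(n-2)k(k-n+1)$ for the integers $1\leqslant k\leqslant n-2$. Then there is a diffeomorphism $F:\oX_1\to\oX_2$, equal to the identity on $\Gamma$, such that $F^*g_2=g_1$.
\end{theorem}

\noindent\textbf{Remarks. 1.} No energy $\lambda>(n-1)^2/4$ is excluded. The manifolds need not be orientable, and their boundaries need not be connected.

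\textbf{2.} For real $\nu$, the kernel of $\mathcal S$ is the boundary two-point function of a scalar field in the Euclidean AdS/CFT correspondence \cite{Wi}. At the masses covered by the theorem, this function determines the bulk metric.

\medskip
A \textit{gauge equivalence} is a diffeomorphism $F$ together with a real function $\omega$ such that
\begin{equation}\label{gauge}
F^*g_2=e^{2\omega}g_1,\qquad F^*L_2=e^{-\frac{n+2}2\omega}\,L_1\,e^{\frac{n-2}2\omega}.
\end{equation}
A conformal change of this kind with $\omega|_{b\X}=0$ leaves $\mathcal S$ unchanged, so the ambiguity in the next statement is unavoidable.

\begin{theorem}\label{T2}
Under the main hypothesis there is a gauge equivalence from $\X_1$ onto $\X_2$, smooth up to the boundary, with $F|_\Gamma=\mathrm{Id}$ and $\omega|_{b\X_1}=0$.
\end{theorem}

Both theorems come from a local one. A function is \textit{flat} if it vanishes to infinite order on the boundary. A \textit{system} is a triple $(\X,g,q)$ as above, in which $\nu\in(0,\infty)\cup(i\mathbb R\setminus\{0\})$ may depend on the boundary component, and which has the following property.

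\smallskip
\noindent(G) \textit{The map $L:\{v\in t^{\nu_+}C^\infty(\oX):Lv\text{ flat}\}\to\{\text{flat functions}\}$ has a continuous symmetric inverse $G$, which is bounded from $tL^2$ to $t^{-1}L^2$. Off the diagonal of $\oX^2$, its kernel is $t(x)^{\nu_+}t(y)^{\nu_+}$ times a smooth function.}
\smallskip

Admissible operators satisfy (G) by \cite{MM,Ma}; see also \cite{JS,GZ}. Write $\gamma v=(t^{-\nu_+}v)|_{b\X}$, and let $P$ be the transpose of $\gamma G$. In the admissible case, $Pf$ is a fixed nonzero multiple of the solution $u$ above.

\begin{theorem}\label{T3}
Suppose that two systems share an open boundary piece $\Gamma$ and a collar of it. Suppose that $g_1-g_2$, $q_1-q_2$ and all $P_1f-P_2f$, $f\in C_c^\infty(\Gamma)$, are flat along $\Gamma$. Then near each point of $\Gamma$ there is a gauge equivalence for which $F-\mathrm{Id}$ and $\omega$ are flat.
\end{theorem}

The continuation theorem of \cite{OA} starts from an open set on which the metrics and their Green functions already agree. In the compact case such a set is obtained by attaching a cap. Nothing can be attached at infinity, where $L$ is conformal to an operator with an inverse square potential. Section~\ref{S3} overcomes this: it shows that the correspondence $P_1f\mapsto P_2f$ is nearly local for the hyperbolic distance.

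Section~\ref{S4} contracts the range of this correspondence to zero. Its scheme is that of \cite{OA}: transfer functionals on shrinking balls, reproduction of affine functions, comparison of degree-raising and degree-lowering operators, and a bootstrap on the radius. We implement it with Gaussian norms at low frequencies and scalar Carleman estimates at high frequencies, and use no result of \cite{OA}. Section~\ref{S5} follows the embedding method of \cite{LTU,LLS}, with quotients of solutions as in \cite{CLLT}.

\section{Intrinsic scattering data}

We first record two ways of meeting the hypothesis of theorem~\ref{T3}.

\begin{proposition}\label{jets}
Under the main hypothesis, the hypothesis of theorem~\ref{T3} holds on a smaller $\Gamma$ after a conformal change of $L_2$ with $\omega|_{b\X_2}=0$.
\end{proposition}

\begin{proof}
Use the normal forms $g_j=t^{-2}(dt^2+h_j(t))$. Suppose that $h_1-h_2=t^kH$ and $q_1-q_2=t^kW$ modulo $t^{k+1}$, with $k\geqslant1$. By \cite{JS}, $\mathcal S_1-\mathcal S_2$ has order $2\nu-k$, and its principal symbol at a unit covector $\xi$ is
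\[
c_1H(\xi,\xi)+c_2W+c_3\tr H ,
\]
with universal coefficients meromorphic in $\nu$.

The coefficients can be computed by Fourier transform on the half-space, where the unperturbed solutions are $t^{(n-1)/2}K_\nu(t|\xi|)$. Up to nonzero factors, $c_1$ and $c_2$ are the values at $j=k+2$ and $j=k$ of
\[
\int_0^\infty t^{j-1}K_\nu(t)^2dt=2^{j-3}\,\Gamma(\tfrac j2+\nu)\Gamma(\tfrac j2)^2\Gamma(\tfrac j2-\nu)/\Gamma(j),
\]
continued in $\nu$. They are finite and nonzero because $2\nu\notin\mathbb Z$.

A conformal change with $\omega=t^k\omega_k$, followed by a return to normal form, adds $2(1+1/k)\omega_kt^kh_0$ to $h_2$ modulo $t^{k+1}$. So we can arrange $\tr H=0$. Averaging the vanishing symbol over $\xi$ gives $W=0$, and then $H=0$. Induction and Borel's lemma make $g_1-g_2$ and $q_1-q_2$ flat. The expansion of $P_jf$ is determined by these Taylor series, $f$ and $\mathcal S_jf$. Hence $P_1f-P_2f$ is flat too.
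\end{proof}

An ordinary boundary with the Dirichlet condition becomes a boundary at infinity with $\nu=1/2$ when the metric near it is divided by the square of the distance to it, and $L$ is transformed as in \eqref{gauge}. We use this convention in the next lemma.

\begin{lemma}\label{ball}
Let two systems contain a common closed coordinate ball $\overline B$, on which the metrics and the operators agree, and suppose that $G_1=G_2$ on $B\times B$. If $B$ is small enough, then the $\X_j\setminus\overline B$ are systems which satisfy the hypothesis of theorem~\ref{T3} with $\Gamma=bB$.
\end{lemma}

\begin{proof}
Locally, $G_j$ is the Dirichlet Green operator of a fixed small ball plus a smooth kernel. Points have zero capacity, so $-\operatorname{Re}G_j$ is coercive on the elements of $H^{-1}$ supported in a sufficiently small ball. The single layer operator of $bB$, which is common to both systems, is therefore invertible.

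Single layer potentials thus solve the exterior Dirichlet problems. The solution is unique, since a solution with zero boundary value, extended by zero, is itself a single layer potential. Subtracting such a potential from $G_j$ gives an operator satisfying (G). Finally, the potentials of the same density for the two systems agree in $B$. By the jump relations they have the same exterior Cauchy data, and hence the same exterior Taylor series.
\end{proof}

\section{Transfer of solutions near infinity}\label{S3}

In this section and the next we assume the hypothesis of theorem~\ref{T3}. Take coordinates $x=(x',t)$ centered at a point of $\Gamma$, with $t^2g_j$ Euclidean at the origin. For $D\subset\mathbb R^n$, a function on $D$ means a function on $D\cap\{t>0\}$, and $L^2$ refers to $dV_g$.

Dilation by $1/\varepsilon$ makes $t^2g_j$ tend to the Euclidean metric. It makes the coefficients of $L_1-L_2$ of size $O((\varepsilon t)^\infty)$. All estimates below are uniform under such dilations, and locally uniform in the base point.

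\subsection{Carleman estimates}

A \textit{weight} on a bounded set $D$ is a function, smooth up to $t=0$, which is strictly convex for some smooth metric conformal to $t^2g_j$. Let
\[
\varphi_\pm=\tfrac12\log(|x-o|^2\pm c^2).
\]
The Hessian of $\varphi_\pm$ for the metric $e^{-2\varphi_\pm}dx^2$ is $\pm c^2e^{-4\varphi_\pm}dx^2$. So after a sufficient dilation $\varphi_+$ is a weight, and so is $-\varphi_-$ if $o_n<-c$.

\begin{lemma}\label{carl}
\textup{a)} Let $h$ be a metric and $\Phi,m$ functions with $\nabla^2\Phi\geqslant\mu h$, $|\Delta\Phi-m|\leqslant\mu/2$ and $|\nabla m|\leqslant\mu^{3/2}/2$. Let $\Lambda=\Delta_h+V+V_0$, where $V$ is a vector field, $|V|\leqslant c\mu^{1/2}$, $|V_0|\leqslant c\mu$ and $c$ is small. Then, for compactly supported $w$,
\[
\mu\int(\mu+|\nabla\Phi|^2)e^{2\Phi}|w|^2\leqslant C\int e^{2\Phi}|\Lambda w|^2 .
\]

\textup{b)} There is $N_0=N_0(\nu)$ such that, for every weight $\varphi$, every $N\geqslant N_0$, all large $\tau$ and all compactly supported $w$,
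\[
\|t^{-N}e^{\tau\varphi}w\|\leqslant C\|t^{-N}e^{\tau\varphi}L_jw\| .
\]
\end{lemma}

\begin{proof}
We may take $w$ real. Put $Z=\nabla\Phi$, $v=e^\Phi w$ and $\Sigma=\Delta+|Z|^2$. Then
\[
e^\Phi\Delta w=\Sigma v-(2Z+m)v+(m-\Delta\Phi)v .
\]
The quantity $\frac14\|\Sigma v-(2Z+m)v\|^2$ is at least $-\langle\Sigma v,(2Z+m)v\rangle$. Integration by parts turns the latter into
\begin{multline}\label{id}
\int 2\nabla^2\Phi(\nabla v,\nabla v)+2\nabla^2\Phi(Z,Z)v^2\\
+(m-\Delta\Phi)(|\nabla v|^2-|Z|^2v^2)+v\,\nabla m\cdot\nabla v .
\end{multline}
Moreover $I:=\int|\nabla v|^2+|Z|^2v^2\geqslant\int(\Delta\Phi)v^2$. In case a), \eqref{id} is therefore at least $\mu I$, which absorbs the remaining terms.

For b), let $h$ be a metric for which $\varphi$ is convex, and put $Y=\nabla t$. The operator $L_j$ is conformally conjugate to $\Delta_h+V_0$, with $|V_0|\leqslant|\nu^2-\frac14||Y|^2t^{-2}+C/t$. Up to a shift of $N$ by one, we take $\Phi=\tau\varphi-N\log t$. Constants may now depend on $N$. We have
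\[
\nabla^2\Phi\geqslant(c\tau-C_1/t)h+Nt^{-2}dt^2,\qquad\Delta\Phi\geqslant c\tau .
\]
Choose $m=\Delta\Phi+2C_1/t$ and put
\[
J=\int t^{-2}\big((Yv)^2+(Y\Phi)^2v^2\big),\qquad H=\int|Y|^4t^{-4}v^2 .
\]
Then \eqref{id} is at least
\[
2c\tau I+2NJ-4C_1\int t^{-1}|Z|^2v^2-\int|v\,\nabla m\cdot\nabla v| .
\]

Split the third term at $t=A/\tau$, with $A$ large. Below this height $|Z|\leqslant C/t$, so the term is at most $\frac c2\tau I+H$ for large $\tau$. Since $\nabla m=-2N|Y|^2t^{-3}Y+O(\tau+t^{-2})$, the last term is at most $NJ+(N+1)H+C\sqrt\tau I$.

Finally, $YY\Phi\geqslant N|Y|^4t^{-2}-C/t-C|Z|$, so that
\[
J\geqslant\int\operatorname{div}\big(t^{-2}(Y\Phi)Y\big)v^2\geqslant(N-1)H-2\sqrt{HJ}-CI .
\]
Hence $2J\geqslant(N-2)H-CI$, and \eqref{id} is at least $c\tau I+(\frac12N^2-2N-2)H$. This absorbs $V_0v$ and $(m-\Delta\Phi)v$ once $N\geqslant N_0(\nu)$.
\end{proof}

Put $\|u\|_D=\|t^{N_0}u\|_{L^2(D)}$, and let $\HH_j(D)$ be the space of solutions of $L_ju=0$ with finite norm. By duality, b) solves $L_je=\phi$ with $\|e^{-\tau\varphi}e\|_D\leqslant C\|e^{-\tau\varphi}\phi\|_D$. Part a) gives a similar solvability statement. If $u$ is a solution near the support of a cutoff $\chi$, we obtain solutions on all of $D$:
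\begin{equation}\label{runge}
u_\tau=\chi u-e_\tau,\qquad L_je_\tau=[L_j,\chi]u .
\end{equation}

\begin{lemma}\label{cauchy}
Let $D\cap\{t>0\}$ be connected, let $D$ meet $\Gamma$, and let $D'\Subset D$. There is $\theta>0$ with the following property. For $N\geqslant N_0$, any $N'$ and $w\in t^NL^2(D)$,
\[
\|t^{-N}w\|_{L^2(D')}\leqslant C\epsilon^\theta A^{1-\theta},
\]
where $\epsilon=\|t^{-N}L_jw\|_{L^2(D)}$ and $A=\epsilon+\|t^{N'}w\|_{L^2(D)}$. One can let $\theta\to1$ as $D'$ shrinks to a point of $\Gamma$.
\end{lemma}

\begin{proof}
Work first near a point of $\Gamma$. Apply b) with fixed $\tau$ to $\chi^kw$, where $\chi$ is a cutoff and $k$ is large. Where $t/\chi$ is small, the commutator is $O(t/\chi)(|d(\chi^kw)|_g+|\chi^kw|)$ and is absorbed by ellipticity. Elsewhere it is $O(t^k)(|dw|_g+|w|)$. So $t^{-N}w$ and $t^{-N}|dw|_g$ are locally bounded in $L^2$ by $CA$.

Consequently, if $-\varphi$ is a weight,
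\begin{equation}\label{max}
\|t^{-N}e^{-\tau\varphi}\chi w\|\leqslant C\|t^{-N}e^{-\tau\varphi}\chi L_jw\|+CA\sup_{\operatorname{supp}d\chi}e^{-\tau\varphi}.
\end{equation}
Take $\varphi=\varphi_-$ with $o$ below the given point, which is then the strict minimum of $\varphi$ on $\{t\geqslant0\}$. Optimizing in $\tau$ proves the estimate near that point, as well as the last assertion. The interior three-ball inequality completes the proof.
\end{proof}

In particular, a solution which is flat along an open piece of the boundary vanishes, as in \cite{Ma}. If $v\in t^{\nu_+}C^\infty$ and $L_jv$ is flat, the Taylor coefficients of $v$ are differential operators applied to $\gamma v$. So such a solution also vanishes if $\gamma v=0$ on an open set.

By duality we obtain the \textit{Runge property}: the functions $P_jf$, with $f$ supported in any given open set, approximate every solution defined near a compact subset of $\X_j$ with connected complement.

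\subsection{Partners}

A \textit{partner} of an $L_1$-solution $u$ on a ball meeting $\Gamma$ is an $L_2$-solution $Tu$ such that $Tu-u$ is flat. It is unique, and $T$ commutes with complex conjugation. By hypothesis $TP_1f=P_2f$. We write $B_\rho=B(0,\rho)$.

\begin{lemma}\label{partner}
Fix $o$ with $o_n<0$, $\rho>|o_n|$ and $\delta>0$. After dilation by $1/\varepsilon$ with $\varepsilon$ small, each $u\in\HH_1(B(o,\rho+\delta))$ of norm one has a partner on $B(o,\rho)$, and $\|Tu-u\|_{B(o,\rho)}=O(\varepsilon^\infty)$. The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
\textit{Step 1: one scale.} We use the duality argument of \cite{RS}. Let $a$ be small, and let $u\in\HH_1(B_a)$ have norm one. Let $\phi$ be smooth with compact support in $B_{a/2}\cap\{t>0\}$, and put $v=G_1\phi$.

Let $v_0$ be a sufficiently long Taylor polynomial of $v$ along $\Gamma$. Then $v-v_0\in t^{N_0}L^2$. For some $l$, both $\|v_0\|_{B_a}$ and $\|t^{-N_0}L_1v_0\|$ are bounded by $C\epsilon$, where $\epsilon=\|\gamma v\|_{H^l(\Gamma\cap B_{2a})}$. For a cutoff $\chi$ in $B_a$ equal to $1$ near $\overline B_{a/2}$,
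\[
\langle u,\phi\rangle=\langle\chi u,L_1v_0\rangle+\langle[L_1,\chi]u,v-v_0\rangle .
\]
Apply lemma~\ref{cauchy} to $v-v_0$ in $B_a\setminus\overline B_{a/2}$, and use (G). For some $\mu$ and all $k$ this gives
\[
|\langle u,\phi\rangle|\leqslant Ce^{\mu k}\epsilon+e^{-k}\|t^{-N_0}\phi\| .
\]
By the Hahn-Banach theorem there are $f_k$ with $\|f_k\|_{H^{-l}}\leqslant Ce^{\mu k}$ and $\|u-P_1f_k\|_{B_{a/2}}\leqslant e^{-k}$.

By (G) and interior estimates, $P_j$ maps $H^{-l}$ continuously into some $t^{-N'}L^2$. If the approximation is measured in this weaker norm, we may take $f_k$ smooth. Now apply lemma~\ref{cauchy}, with $\theta$ near $1$, to $(P_2-P_1)(f_{k+1}-f_k)$. The series of these functions converges in every $t^NL^2(B_{ca})$, for some $c>0$. Thus $T:\HH_1(B_a)\to\HH_2(B_{ca})$ is bounded. Call its norm $A(a)$.

\textit{Step 2: all smaller scales.} Dilate so that $a=1$, and let $u\in\HH_1(B_{1/2})$ have norm one. Use \eqref{runge} with the weight $\frac12\log(|x|^2+c_0^2)$ and $\chi=1$ on $B_{1/4}$. The differences $u_{k+1}-u_k$ have norms $O(6^k)$ on $B_1$ and $O((6c_0)^k)$ on $B_{c_0}$.

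By dilation, the exponent $\theta$ of lemma~\ref{cauchy} for $B_{c/2}\subset B_c$ does not depend on $c$. We can therefore fix $c_0$ with $6c_0^\theta<1$ before choosing $a$, and take $c\leqslant c_0$. The functions $(T-\mathrm{Id})(u_{k+1}-u_k)$ are then summable on $B_{c/2}$. Since $L_1-L_2=O(a^\infty)$,
\[
\|Tu-u\|_{B_{c/2}}\leqslant O(a^\infty)(1+A(a)).
\]
Hence $A(2^{-k}a)$ stays bounded, and $T-\mathrm{Id}=O(a^\infty)$ from $B_a$ to $B_{ca/2}$ as $a\to0$.

\textit{Step 3: sharp radii.} Take $\varphi=\varphi_+$ and $\varphi'=(1+\eta)\varphi_-+C(o)\eta$, both centered at $o$ and viewed as functions of $|x-o|$. Choose $\eta$, and then the parameter of $\varphi_\pm$, so small that $\varphi'\geqslant\varphi$ on $\{t\geqslant0\}$ and $\varphi'(\rho)<\varphi(\rho+\delta/2)$.

Use \eqref{runge} on a very large ball, with $\chi=1$ on $B(o,\rho+\delta/2)$, and put $w_k=(T-\mathrm{Id})(u_{k+1}-u_k)$. By step 2,
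\[
\|w_k\|_{B_{3\Lambda}}\leqslant O(\varepsilon^\infty)(C\Lambda)^ke^{-k\varphi(\rho+\delta/2)},
\]
with $C$ independent of $\Lambda$. For large $\Lambda$ we have $e^{\varphi'}\geqslant C\Lambda$ outside $B_\Lambda$. So \eqref{max} with $\varphi'$ gives
\[
\|w_k\|_{B(o,\rho)}\leqslant O(\varepsilon^\infty)e^{k(\varphi'(\rho)-\varphi(\rho+\delta/2))}.
\]
The same bound holds with any weight $t^{-N}$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proposition}\label{local}
Let $\delta>0$. For $x$ near the base point with $t(x)$ small, there is $\phi_x$, supported in the $g_1$-ball $B(x,\delta)$, such that $\|\phi_x\|_{L^1}=O(t(x)^\infty)$ and
\[
Tu(x)-u(x)=\int\phi_xu,\qquad u\in\HH_1(B_a).
\]
\end{proposition}

\begin{proof}
Translate and dilate so that $x=e_n$. Consider balls $D=B(o,|x-o|+\delta')$ with $o_n<0$. Taking distant centers, we find finitely many of them whose closures intersect inside the cylinder
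\[
Z=\{|y'|\leqslant\delta,\ y_n\leqslant1+\delta\}.
\]

For $y\in\X_1\setminus\overline D$, lemma~\ref{partner} defines $K_D(y)=(TG_1(\cdot,y))(x)$. This is an $L_1$-solution of class $t^{\nu_+}C^\infty$. Since $TP_1=P_2$, it satisfies
\begin{equation}\label{trace}
\gamma K_D=\gamma G_2(x,\cdot)\quad\text{on }\Gamma\setminus\overline D.
\end{equation}
With the indices exchanged, the lemma gives an $L_1$-solution $K_0$ on $D_0=B(-e_n,2-\delta)$ such that $K_0-G_2(x,\cdot)$ is flat. It also satisfies \eqref{trace}.

By unique continuation from the boundary, the $K_D$ agree on their common domains. They agree with $K_0$ on $D_0\setminus Z$, each component of which reaches $\Gamma$. Together these functions define a solution $K\in t^{\nu_+}C^\infty$ on $\X_1\setminus B(x,C\delta)$.

Let $\chi$ be a cutoff equal to $1$ near this last ball and supported in its double. By (G) and \eqref{trace},
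\[
\langle L_1((1-\chi)K),P_1f\rangle=\langle\gamma K,f\rangle=P_2f(x).
\]
So $\phi_x=L_1\big((1-\chi)(K-G_1(x,\cdot))\big)$ gives the formula for $u=P_1f$. Step 1 above extends it to all $u\in\HH_1(B_a)$.

By (G), the Green functions occurring here are bounded by powers of $1/\varepsilon$. Hence so is $K-G_1(x,\cdot)$. By lemma~\ref{partner}, this difference is $O(\varepsilon^\infty)$ on an open part of the annulus around $x$. The three-ball inequality gives $\phi_x=O(\varepsilon^\infty)$. It remains to rename $\delta$.
\end{proof}

By the Runge property, $T$ now acts on local solutions: near infinity it sends a real $L_1$-solution on a $g_1$-ball to a real $L_2$-solution on a slightly smaller ball.

\section{Contraction of the transfer, proof of theorem~\ref{T3}}\label{S4}

From now on $g=g_1$ and all functions are real. Balls, derivatives and $L^2$ norms refer to $g$, whose geometry is bounded.

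\subsection{The gauge and the radii}

Fix a small $\ell_0$. On each ball of radius $2\ell_0$, solve the Dirichlet problem for $L_1$ with the harmonic polynomials of degree at most two as data. On the ball of radius $\ell_0$, the $2$-jets of these solutions span, uniformly, the hyperplane defined by $L_1$. A partition of unity then gives solutions $U_x^0,\dots,U^n_x$ on $B(x,\ell_0)$, uniformly smooth in $x$, such that in normal coordinates $z$ at $x$
\[
U_x^0=1+O(|z|^2),\qquad U_x^i=z_i+O(|z|^2).
\]

By proposition~\ref{local} and the implicit function theorem, the equations
\[
(TU_x^i)(F(x))=0\quad(i\geqslant1),\qquad c_*(x)\,(TU^0_x)(F(x))=1
\]
define $F$ and $c_*$ near infinity, with $F-\mathrm{Id}$ and $c_*-1$ flat. Replace $T$ by $c_*F^*T$, and transform $L_2$ accordingly. Multiply $L_2$ by a function so that the principal symbol of $\BB=L_2-L_1$ is trace-free. Then $\BB$ is flat and the estimate of proposition~\ref{local} still holds. The functional $S_xu=Su(x)=Tu(x)-u(x)$ satisfies
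\begin{equation}\label{basic}
L_2Su=-\BB u,\qquad S_xU_x^i=0 .
\end{equation}
We shall prove that $\BB=0$ near the base point.

Dilate by $1/\varepsilon$, and map the half-space conformally onto the ball $|\xi|<1$, sending the base point to $e_1$. On $\Omega=\{\xi_1>0\}$ we have $g=\widetilde g/\varrho^2$, where $\varrho=(1-|\xi|^2)/2$ and $\widetilde g$ tends smoothly to the Euclidean metric as $\varepsilon\to0$. For $\sigma\geqslant1$ put
\[
\phi=|\xi+e_1|^2-\tfrac72,\qquad\psi=\Theta\int_0^\sigma e^{y\phi}\,dy,\qquad r=e^{-\psi},\qquad R=r^{0.49}.
\]
We choose $\Theta$ large and then $\varepsilon$ small, both independently of $\sigma$. As $\sigma\to\infty$, $r$ tends to $0$ near $e_1$. On the \textit{edge} $\{\xi_1\leqslant2/3\}$ it stays bounded below.

We have $\psi\geqslant c\Theta$. Treating $\phi\geqslant-1/\sigma$ and $\phi<-1/\sigma$ separately gives $|\nabla^j\psi|\leqslant C_j\psi^{j+1}$. The letter $\varpi$ will denote any bound of the form $C\psi^C$. In particular, $r$ is nearly constant on balls of radius $r^\eta$, for each fixed $\eta>0$.

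For all $\theta\geqslant0$, the sectional curvatures satisfy
\begin{equation}\label{curv}
\sec(e^{2\theta\psi}g)\leqslant-c\,e^{-2\theta\psi}.
\end{equation}
Indeed, put $w=\theta\psi-\log\varrho$. On a plane $\Pi$, with derivatives taken for $\widetilde g$,
\[
-e^{2\theta\psi}\sec=\varrho^2\big(\tr_\Pi\nabla^2w+|\nabla w|^2_{\Pi^\perp}-\sec\widetilde g\big).
\]
Since $\psi$ is convex, in the Euclidean case this is at least
\[
2\varrho+|\xi|_\Pi^2+|\xi+a(\xi+e_1)|_{\Pi^\perp}^2
\]
for some $a\geqslant0$. If the first two terms are small, the third is at least $1/4$, because $\xi_1>0$. The argument is stable under small changes of $\widetilde g$.

Let $D_x$ be the closed unit ball at $x$ for the metric $g/R^2$. Let $M(x)$ be the least constant such that $|S_xu|\leqslant M(x)\sup_{D_x}|u|$. Consider the statement
\[
(\mathrm H_\sigma)\qquad|\BB|+|\nabla\BB|\leqslant r^{5/4}\ \text{ on }\Omega,\qquad\|r^mM\|_{L^2(\Omega)}\leqslant1 .
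\]
Here $|\BB|$ is the size of the coefficients of $\BB$. The exponent $m$ is fixed at the end, and no exponent $C$ below depends on it.

For small $\varepsilon$, proposition~\ref{local} gives $(\mathrm H_1)$. It also shows that on the edge $M$ and $\BB$ are $O((\varepsilon\varrho)^\infty)$, uniformly in $\sigma$. We assume $(\mathrm H_\sigma)$ and improve it.

\subsection{Low frequencies}

Let $\gamma_r$ be the centered Gaussian density of variance $r(x)^2$ on $T_x\X$, and put
\[
\|u\|_{x,\ell}^2=\int_{|z|<\ell}u(\exp_xz)^2\gamma_r(z)\,dz .
\]
Let $Q(x)$ be the norm of $S_x$ on $L_1$-solutions, for $\|\cdot\|_{x,\ell_0}$. Since $Q\leqslant C_\sigma M$, it lies in $L^2$. We work on $\{\xi_1>1/4\}$ and set
\[
Q^*(x)=\|Q+r^mM\|_{L^2(B(x,R))}+\|\BB\|_{C^2(B(x,\ell_0))}.
\]
Then $\|Q^*\|_{L^2}\leqslant C(1+\|Q\|_{L^2})$.

\begin{lemma}\label{trunc}
There is $A$ such that every solution $u$ on $B(x,2AR)$ satisfies
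\[
\|Su\|_{C^3(B(x,r^3))}\leqslant r^{-C}Q^*(x)\|u\|_{x,2AR}.
\]
\end{lemma}

\begin{proof}
Let $\ell=AR$, and let $\beta$ be a bump function equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. For a small fixed $c$, lemma~\ref{carl}.a applies to
\[
\Phi=\big(|z|^2-c\ell^2\beta(z/\ell)\big)/4r^2 .
\]
If $A$ is large, $\Phi\leqslant-R^2/r^2$ on $|z|\leqslant3R$. Cut $u$ off in $\ell/2<|z|<3\ell/4$ and use \eqref{runge} on $B(x,\ell_0)$. The correction is exponentially small on $D_x$, so
\[
|S_xu|\leqslant r^{-C}\big(Q(x)+e^{-R^2/r^2}M(x)\big)\|u\|_{x,AR}.
\]
Gaussian densities centered within $2r^3$ of $x$ are comparable. So this inequality at neighboring points, together with interior estimates for \eqref{basic}, gives the result.
\end{proof}

Write $v=z/r$. Let $\mathcal F=\bigoplus\mathcal F_k$ be the bundle of harmonic polynomials in $v$, with the $L^2$ norm $|\cdot|$ of the standard Gaussian measure, and let $\NN$ be the degree operator. We only use degrees at most
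\[
\bar k=A'R^2/r^2=A'r^{-1.02},
\]
with $A'$ fixed. On polynomials of degree at most $k$, the operators $v_i$ and $\partial_{v_i}$ have norm $O(\sqrt{k+1})$. Thus each factor $|z|$ costs $O(R)$.

For $s\in\mathcal F_x$ define
\[
[s]_xu=\int\chi(|z|)\,s(z/r)\gamma_r(z)\,u(y)\,dV(y),\qquad z=\exp_x^{-1}y,
\]
where $\chi$ is a fixed cutoff, equal to $1$ near $0$ and supported in $[0,\ell_0/3)$. Functionals are normed on solutions by $\|\cdot\|_{x,\ell}$, for any $\ell\in[\ell_0/2,\ell_0]$.

On $\mathcal F$, let $b_i^*=\partial_{v_i}$. Its adjoint $b_i$ sends $s\in\mathcal F_k$ to the component of $v_is$ in $\mathcal F_{k+1}$. Put $\Omega_{ij}=v_i\partial_{v_j}-v_j\partial_{v_i}$ and $D^\pm=\nabla\pm\NN\,d\psi$.

\begin{lemma}\label{model}
For degrees at most $\bar k+1$, the following hold.

\textup{a)} $C^{-1}|s|\leqslant\|[s]_x\|\leqslant C|s|$.

\textup{b)} Given $j$, one can choose $A'$ so that $\|u\|_{x,3AR}\leqslant r^j$ for every solution $u$ of norm one which is annihilated by all $[s]_x$ with $\deg s\leqslant\bar k$.

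\textup{c)} There is a constant multiple $\mathcal W$ of $\sum\mathrm{Rm}_{ijkl}\Omega_{ij}\Omega_{kl}$ with the following property. Put
\[
\mathsf P=r(D^-\!\cdot D^-+\mathcal W)+2b\cdot D^-,\qquad\ee(s)=|\nabla s|+|(\NN+1)s| .
\]
Then every section $s$ satisfies
\[
\|rL_2[s]-[\mathsf Ps]\|\leqslant r^{1/5}\big(\ee(s)+r^2|\nabla^2s|\big),
\]
where $L_2$ acts on the center $x$.
\end{lemma}

\begin{proof}
a) We have
\begin{equation}\label{normal}
r^2L_1-\Delta_v=r^2\big(O(|v|^2)\partial_v^2+O(|v|)\partial_v+O(1)\big).
\end{equation}
Lemma~\ref{carl}.a with $\Phi=|v|^2/4$ solves $r^2L_1e=f$ with $\|e\|\leqslant C\|f/(1+|v|)\|$. So $s$ differs from a solution by $O(r^2\bar k^{3/2}|s|)=O(r^{0.47}|s|)$. Testing $[s]_x$ on that solution gives the lower bound. The upper bound is the Cauchy-Schwarz inequality.

b) Suppose that $u$ has Gaussian norm at most $\epsilon$ on $|v|<3V$, where $V\leqslant\bar k^{1/2}$ is a fixed multiple of $R/r$. Let $\chi_1$ cut off between $V$ and $2V$. By interior estimates, each derivative of $u$ costs $CV$. So \eqref{normal} gives
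\[
\|\Delta_v(\chi_1u)/(1+|v|)\|\leqslant C(r^2V^3+V^{-1})\epsilon\leqslant r^{0.4}\epsilon .
\]
Thus $\chi_1u$ is within $Cr^{0.4}\epsilon$ of an entire harmonic function. Split that function as $f'+f''$ at the degree $cV^2$.

In degree $k$ the radial mass density is $|v|^{2k+n-1}e^{-|v|^2/2}$. For small $c$ and then small $c'$, it follows that $f'$ is $O(r^\infty)$ on $|v|>V$, and $f''$ is $O(r^\infty)$ on $|v|<3c'V$. From $[f']_xu=0$ we obtain $|f'|\leqslant Cr^{0.4}\epsilon+O(r^\infty)$. The same bound then holds for $u$ on $|v|<3c'V$. Iterate $3j$ times.

c) Put $\kk(x,z)=s(x,z/r)\gamma_r(z)$, and let $\nabla$ also denote horizontal differentiation on $T\X$. Since $L_1$ is symmetric, $L_2[s]$ is represented on solutions by $(L_{2,x}-L_{1,y})(\chi\kk)$. The Taylor expansion of Jacobi fields gives
\begin{multline*}
(\Delta_x-\Delta_y)\kk=(\nabla\cdot\nabla-2\nabla\cdot\partial_z+\mathcal W)\kk\\
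+O(|z|^3)\partial_z^2\kk+O(|z|^2)\partial_z\nabla\kk+O(|z|)\partial_z\kk+O(|z|)\nabla\kk .
\end{multline*}
After division by $\gamma_r$, the derivatives of $\kk$ have the following bounds in Gaussian norm, with $\ee=\ee(s)$:
\[
\partial_z^j\kk:\ Cr^{-j}\ee\quad(j\leqslant2),\qquad\nabla\kk:\ \varpi\ee,
\]
\[
\partial_z\nabla\kk:\ \varpi r^{-1}\bar k^{1/2}\ee,\qquad\nabla^2\kk:\ |\nabla^2s|+\varpi\bar k\,\ee .
\]
Multiplied by $r$, the remainders, the potentials and the terms from $\chi$ are therefore $O(\varpi r^{0.47}\ee)$. By $(\mathrm H_\sigma)$, the term $r\BB_x\kk$ is $O(r^{1/4}(\ee+r^2|\nabla^2s|))$.

For the main term, write $\kk=\mathsf a(x,-\partial_z)\gamma_r$ with $\mathsf a=r^{\NN}s$. Since $\nabla\gamma_r=\frac12\,d(r^2)\,\Delta_z\gamma_r$,
\[
(\nabla\cdot\nabla-2\nabla\cdot\partial_z)\kk=(\nabla\cdot\nabla\mathsf a+2b\cdot\nabla\mathsf a)(-\partial_z)\gamma_r+\Delta_z\kk_1 .
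\]
Here $\kk_1$ collects the terms containing $d(r^2)$ and the trace part of $\nabla\mathsf a$. The first term, together with $\mathcal W\kk$, represents $r^{-1}[\mathsf Ps]$.

The function $\partial_z^2\kk_1$ obeys the same bound as $\partial_z\nabla\kk$. On solutions we may replace $\Delta_z\kk_1$ by $(\Delta_z-L_{1,y})\kk_1$. By \eqref{normal}, $r$ times this is again $O(\varpi r^{0.47}\ee)$.
\end{proof}

The next lemma rests on the Pestov identity for trace-free symmetric tensors; see \cite{PSU}.

\begin{lemma}\label{pestov}
For compactly supported sections $s=\sum s_k$ of degree at most $\bar k$,
\[
\int|s|^2+r^{1/5}\ee(s)^2+r^{21/5}|\nabla^2s|^2\leqslant C\int|\mathsf Ps|^2+\varpi\,\ee(s_0+s_1)^2 .
\]
\end{lemma}

\begin{proof}
Put $Y=b\cdot D^-$ and $\widetilde Y=-b^*\cdot D^+$. Fix $k\geqslant2$, and let $d=k+\frac n2-1$ and $\omega=k\psi/d$. Regard $e^{-(n-2)\omega/2}s_k$ as a tensor written in orthonormal frames of $e^{2\omega}g$, and let $w$ be its covariant derivative for that metric. The formula for a conformal change of connection gives
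\[
\alpha:=\|b\cdot w\|^2=\|Ys_k\|^2,\qquad\beta:=\|b^*\cdot w\|^2=\|\widetilde Ys_k\|^2 .
\]

On $\mathcal F_k$ we have $b_j^*b_i=\delta_{ij}+b_ib_j^*-d^{-1}b_jb_i^*$. Commuting two derivatives yields
\[
\alpha-\beta=\|w\|^2-\beta/d+\mathcal R ,
\]
where $\mathcal R$ is the integral of minus the curvature form on the bivector $v\wedge\partial_vs_k$. By \eqref{curv}, $\mathcal R\geqslant ck(k+n-2)\|s_k\|^2$.

The maps $p\mapsto(b_i^*p)_i$ on $\mathcal F_{k+1}$ and $p\mapsto(b_ip)_i$ on $\mathcal F_{k-1}$ have orthogonal ranges. Their squared norms are at most $k+1$ and $k+n-1$. Hence
\[
\|w\|^2\geqslant\frac{\alpha}{k+1}+\frac\beta{k+n-1}.
\]
Since $2k+n\geqslant5$, we have $\frac56\big(\frac1{k+1}+\frac1{k+n-1}\big)\geqslant\frac1d$. It follows that
\begin{equation}\label{gain}
\|Ys_k\|^2-\|\widetilde Ys_k\|^2\geqslant\tfrac16\|w\|^2+\mathcal R\geqslant\int c|s_k|^2+\varpi^{-1}\ee(s_k)^2 .
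\end{equation}

Now write $\mathsf P=\mathsf A+2Y$. Then
\begin{multline*}
\|\mathsf Ps\|^2-\|(\mathsf A^*+2\widetilde Y)s\|^2=4\big(\|Ys\|^2-\|\widetilde Ys\|^2\big)\\
+\langle[\mathsf A^*,\mathsf A]s,s\rangle+4\langle(Y^*\mathsf A-\mathsf A\widetilde Y)s,s\rangle .
\end{multline*}
Assign order one to $\nabla$, $\NN$ and $\Omega_{ij}$. Commuting these with each other, with $b^*$ or with a function lowers the total order by one. Moreover,
\[
\mathsf A-\mathsf A^*=r(\NN+1)\big(O(\varpi)\nabla+O(\varpi)\big),\qquad Y^*-\widetilde Y=b^*\cdot d\psi .
\]
So $[\mathsf A^*,\mathsf A]$ is $r^2(\NN+1)$ times an operator of order two. Likewise $Y^*\mathsf A-\mathsf A\widetilde Y$ is a sum of terms $rb_i^*$ times operators of order two. All coefficients are $O(\varpi)$.

After one integration by parts, the last two forms are bounded by $\int\varpi r^{0.49}\ee(s)^2$, which \eqref{gain} absorbs. This bounds the first two terms of the statement. For the third, use
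\[
|r^2\nabla\cdot\nabla s|\leqslant r|\mathsf Ps|+\varpi r^{0.49}\ee(s)
\]
and Bochner's formula.
\end{proof}

\begin{proposition}\label{L2}
$\|Q\|_{L^2(\Omega)}\leqslant C$, with $C$ independent of $\sigma$.
\end{proposition}

\begin{proof}
Fix $x_1$, and let $\HH$ be the Hilbert space of solutions with the norm $\|\cdot\|_{x_1,3\ell_0/4}$. For $x\in B(x_1,r^3)$, let $[s(x)]_x$ be the orthogonal projection of $S_x\in\HH^*$ on $\{[s]_x:\deg s\leqslant\bar k(x_1)\}$. Put $E_x=S_x-[s(x)]_x$.

We have $E_xu=S_xu'$, where $u'$ is the projection of $u$ on the common kernel of the $[s]_x$. Lemmas~\ref{trunc} and~\ref{model}.b give $\|E_x\|\leqslant r^{j-C}Q^*$. Lemmas~\ref{trunc} and~\ref{model}.a bound the $C^3$ norm of $x\mapsto E_x$ by $r^{-C}Q^*$, with $C$ independent of $j$.

Fix $j$ large and interpolate. Patch the local sections by a partition of unity at the scale $r^3$, and enlarge $A'$. We obtain a section $s$ such that
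\begin{equation}\label{rep}
S=[s]+E,\qquad\|E\|_{C^2}\leqslant r^{10}Q^* .
\end{equation}

By \eqref{basic}, $[s]_xU_x^i=-E_xU_x^i$. The left side is $s_0$ for $i=0$, and $r\,b_i^*s_1$ for $i\geqslant1$, up to a linear form in $s$ which is $O(\varpi r^2)$ together with its derivative. Hence
\[
\ee(s_0+s_1)\leqslant\varpi r\,\ee(s)+r^5Q^* .
\]

By \eqref{basic} again, $\|rL_2S\|\leqslant C|\BB|/r\leqslant C|\BB|^{1/5}$. This is bounded in $L^2$ because $\BB$ is flat.

Apply lemmas~\ref{model} and~\ref{pestov} to $\chi_1\chi_2s$. Here $\chi_1$ cuts off in $1/3<\xi_1<1/2$, and $\chi_2$ cuts off in $\varrho_*<\varrho<2\varrho_*$. The terms containing derivatives of $\chi_1$ lie on the edge, so they are negligible by proposition~\ref{local}. Those containing derivatives of $\chi_2$ tend to zero with $\varrho_*$, since $\sigma$ is fixed and $Q^*\in L^2$. The error in lemma~\ref{model}.c is absorbed by the left side of lemma~\ref{pestov}. We find
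\[
\|\chi_1s\|_{L^2}\leqslant C(1+\|rQ^*\|_{L^2}).
\]
By \eqref{rep}, $\|Q\|_{L^2}\leqslant C+C(\sup r)\|Q\|_{L^2}$, and $\sup r$ is small.
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{high}
Let $\xi_1(x_0)\geqslant1/2$, and let $D^-_{x_0}$ be the ball of radius $1-r(x_0)^2$ at $x_0$ for the metric $g/R^2$. Then
\[
|S_{x_0}u|\leqslant r^{-C}Q^*(x_0)\sup_{D^-_{x_0}}|u| .
\]
\end{lemma}

\begin{proof}
In this proof distances refer to $h=R(x_0)^2g/R^2$, and from here on $r,R$ denote their values at $x_0$. Each $D_x$ is then a ball of radius $R$. On $B=B(x_0,6AR)$ the curvature of $h$ is at most $-c$, by \eqref{curv}. The curvature and its derivatives are $O(\varpi)$.

\textit{Two weights.} Fix $y_0\in bD_{x_0}$. Through the midpoint of the geodesic $x_0y_0$, take the hypersurface swept out by the geodesics orthogonal to it. Let $d$ be the signed distance to this hypersurface, increasing towards $y_0$. Then $|\nabla^3d|\leqslant\varpi$, and $\nabla^2d=0$ at the midpoint. On $(\nabla d)^\perp$, the Riccati equation gives $\nabla^2d\geqslant c_1R$ at $y_0$ and $\nabla^2d\leqslant-c_1R$ at $x_0$.

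Put $\kappa=c_1R/1000$, $\ell=R^{1.01}$, $\delta=\kappa\ell^2$ and $\rho=\dist(\cdot,y_0)$. Define
\begin{align*}
\varphi&=d-d(y_0)+\kappa\rho^2+\rho^4/\ell,\\
\varphi'&=d-d(x_0)+60\kappa\dist(\cdot,x_0)^2-5\delta .
\end{align*}
On $B$ we have $\nabla^2\varphi\geqslant\kappa-\varpi\rho+\rho^2/\ell\geqslant\kappa/2$. On $B(x_0,\ell)$, the Hessian of $\varphi'$ for the metric $e^{c_1Rd}h$ is at most $-\kappa$. Indeed, up to $o(R)$, this conformal change adds $-c_1R/2$ to the Hessian along $\nabla d$ and $c_1R/2$ across it.

The third derivatives of both functions are $O(R^{-0.01})$. Let $\tau_0=R/8r^2$. Then $\tau_0\geqslant R^{-3.08}/8$ and $\tau_0\delta\geqslant cR^{-0.06}$. For $\tau\geqslant\tau_0$, lemma~\ref{carl}.a therefore applies to $L_1$ with $\Phi=\tau\varphi$. It also applies to $L_2$ with $\Phi=-\tau\varphi'$: since $|\BB|+|\nabla\BB|=o(\kappa)$, we may take for the function $m$ of that lemma the Laplacian of $\Phi$ in the metric $e^{c_1Rd}h$.

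Let $x\in B(x_0,\ell)$. The point $y(x)=\exp_x(R\nabla d)$ is within $2\ell$ of $y_0$, and on $D_x$
\[
d\leqslant d(x)+R-c\dist(\cdot,y(x))^2/R .
\]
Hence $\sup_{D_x}\varphi\leqslant d(x)-d(x_0)+9\delta$. This is at most $\varphi'(x)$ on the collar $\ell/2\leqslant\dist(x,x_0)\leqslant\ell$.

\textit{One direction.} Let $u$ be a solution on $B(x_0,4AR)$ with $|u|\leqslant e^{\tau\varphi}$. Then $|Su|\leqslant Me^{\tau\varphi'}$ on the collar. Also $\varphi\leqslant\varphi'$ on $B(x_0,\ell)$, which controls the source in \eqref{basic}. The Carleman estimate for $L_2$ and interior estimates give
\begin{equation}\label{decay}
|S_{x_0}u|\leqslant r^{-m}\tau^Ce^{-5\tau\delta}Q^*(x_0).
\end{equation}

Now let $u$ be a solution near $\overline B$ with $|u|\leqslant1$ on
\[
E(y_0)=\{\varphi\leqslant-2\delta\}\cap\overline B .
\]
Use \eqref{runge} on $B(x_0,5AR)$, with $\chi$ passing from $1$ to $0$ in $-4\delta<\varphi<-3\delta$. On $B(x_0,4AR)$ we get $|e_\tau|\leqslant\tau^Ce^{\tau(\varphi+4\delta)}$. By \eqref{decay}, $S_{x_0}(u-u_\tau)\to0$ and
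\[
\sum_{\tau\in\tau_0+\mathbb N}|S_{x_0}(u_{\tau+1}-u_\tau)|=O(r^\infty)\,Q^*(x_0).
\]

It remains to treat $u_{\tau_0}$. Since $\varphi+4\delta\leqslant1.1|z|-0.9R\leqslant|z|^2/R$, we have $|u_{\tau_0}|\leqslant r^{-C}e^{|z|^2/8r^2}$, so lemma~\ref{trunc} applies. Thus
\begin{equation}\label{carrier}
|S_{x_0}u|\leqslant r^{-C}Q^*(x_0)\sup_{E(y_0)}|u| .
\end{equation}

\textit{All directions.} By \eqref{carrier}, $S_{x_0}$ is represented by a measure on $E(y_0)$ of mass at most $r^{-C}Q^*$. Take the potential of this measure for the Dirichlet Green function of $L_1$ on the $g$-ball of radius $\ell_0$. Outside $\overline B$ the potential does not depend on $y_0$.

The sets $E(y_0)$ are convex and contain $x_0$, so the complement of any two of them is connected. By unique continuation, the potentials define one solution $K$ outside $\bigcap_{y_0}E(y_0)$.

A point at distance at least $R-\delta$ from $x_0$ is at distance at least $\delta$ from $E(y_0)$, for the $y_0$ on the same ray. So $|K|\leqslant r^{-C}Q^*$ at such points. Let $\chi$ pass from $1$ to $0$ between the radii $R-\delta$ and $R-\delta/2$. Green's formula gives $S_{x_0}u=\int K\,L_1(\chi u)$. Since $\delta/4\geqslant Rr^2$, the lemma follows.
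\end{proof}

\subsection{Proof of theorem~\ref{T3}}

Take $m=C+1$, with the exponent $C$ of lemma~\ref{high}. By proposition~\ref{L2} and the bounds on the edge, the second inequality of $(\mathrm H_\sigma)$ holds with $1/2$ in place of $1$ and with $D_x^-$ in place of $D_x$.

To improve the first inequality at $x_0$, let $u$ run over the finite family of solutions with spanning $2$-jets near $x_0$. Subtracting a combination of the $U_x^i$ removes the $1$-jet of $u$ at $x$. By \eqref{basic},
\[
|Su(x)|\leqslant Cr^2Q(x).
\]
The function $Su$ does not depend on $\sigma$, and all its derivatives are uniformly bounded. Interpolation on $B(x_0,r^\eta)$, with $\eta$ small, bounds its derivatives of order at most three at $x_0$ by $Cr^{3/2}$. The functions $\BB u=-L_2Su$ and the trace condition determine the coefficients of $\BB$. Hence
\[
|\BB|+|\nabla\BB|\leqslant Cr^{3/2}\leqslant\tfrac12r^{5/4}.
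\]

These improvements imply $(\mathrm H_{\sigma'})$ for $\sigma\leqslant\sigma'\leqslant\sigma+\epsilon$, where $\epsilon$ is bounded below for bounded $\sigma$. So $(\mathrm H_\sigma)$ holds for every $\sigma$, and $\BB=0$ near $e_1$.

In the original notation, this says that $F^*g_2=e^{2\omega}g_1$ with $\omega$ flat, and that $c_*F^*$ identifies the solutions of the two equations. Multiplication by $e^{(n-2)\omega/2}/c_*$ then relates two operators of the form $\Delta_{g_1}+\text{potential}$. Comparing their first order terms shows that this function is constant, hence equal to $1$. This is \eqref{gauge}. \qed

\section{Global unicity, proofs of theorems~\ref{T1} and~\ref{T2}}\label{S5}

\subsection{Proof of theorem~\ref{T2}}

Make the conformal change of proposition~\ref{jets}, and apply theorem~\ref{T3}. We get a gauge equivalence on a half-neighborhood $V_0$ of a point of $\Gamma$. By unique continuation it satisfies
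\begin{equation}\label{match}
P_1f=e^{\frac{n-2}2\omega}F^*P_2f,\qquad f\in C_c^\infty(\Gamma).
\end{equation}
By the Runge property, the quotients $P_jf/P_jf_0$ separate the points of $\X_j$. So \eqref{match} determines $F$ and makes it injective. There is therefore a largest connected open set $U\supset V_0$ carrying such an equivalence.

On $U\times U$ the Green functions correspond. Indeed, for a fixed pole their difference is a solution, and by \eqref{match} it is flat along $\Gamma\cap\overline V_0$.

\textit{Limit points.} Let $x_k\in U$ tend to $p_1\in\oX_1$, with $F(x_k)\to p_2\in\oX_2$. Use only data $f$ supported in an open subset $\Gamma'$ of $\Gamma$ whose closure avoids both points.

If $p_j$ is interior, the $1$-jet of $P_jf$ at $p_j$ is arbitrary. If $p_j\in b\X_j$, then near $p_j$
\[
P_jf=t^{\nu_+}\big((1+at)\gamma P_jf+O(t^2)\big),
\]
with $a$ independent of $f$, and the $1$-jet of $\gamma P_jf$ at $p_j$ is arbitrary. To see this, suppose that a distribution $\mu$ supported at $p_j$ annihilates all these functions. Then $\gamma P_j\mu=0$ on $\Gamma'$, so $P_j\mu=0$. But $\gamma G_j$ is onto, by (G) and the existence of formal solutions. Hence $\mu=0$.

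For generic $f_0,f_1$, the metrics
\[
\widehat g_j=|d\operatorname{Re}(P_jf_1/P_jf_0)|_{g_j}^2\,g_j
\]
are thus smooth and nondegenerate near $p_j$ in $\oX_j$, and $F^*\widehat g_2=\widehat g_1$. The Gram matrices of the differentials $d\operatorname{Re}(P_jf/P_jf_0)$ for these metrics agree at $p_1$ and $p_2$. These differentials span a space of dimension $n$ at an interior point, and $n-1$ at a boundary point. So $p_1$ and $p_2$ are both interior or both on the boundary.

\textit{Continuation.} Suppose $U\neq\X_1$. Choose a small coordinate ball $B\subset U$ whose closure meets $bU$ at exactly one point $p_1\in\X_1$. The limit $p_2$ is interior, and it is unique because the quotients separate points. The real parts of $n$ generic quotients are coordinates at both points. In these coordinates $F$ is the identity, so $(F,\omega)$ extends smoothly to $\overline B$.

Transform the second system by a smooth extension of $\omega$. Lemma~\ref{ball} and theorem~\ref{T3} extend the equivalence across $bB$ near $p_1$. Identity \eqref{match} persists by unique continuation, which contradicts the maximality of $U$. Hence $U=\X_1$. The map $F$ is open and proper, so it is onto.

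\textit{The boundary.} Near corresponding boundary limit points, $F$ is an isometry between the interiors of the smooth manifolds with boundary $(\oX_j,\widehat g_j)$. It extends to their completions. The extension is smooth, as one sees in boundary normal coordinates. Then $\omega$ is smooth on $\oX_1$, and it vanishes on $b\X_1$ because both metrics are asymptotically hyperbolic. The leading terms in \eqref{match} show that $f$ is a nowhere vanishing multiple of $f\circ F$ for every $f\in C_c^\infty(\Gamma)$. Therefore $F|_\Gamma=\mathrm{Id}$. \qed

\subsection{Proof of theorem~\ref{T1}}

Apply \eqref{gauge} to the constant function $1$. If $n=2$, we obtain $\lambda e^{2\omega}=\lambda$. Admissibility excludes $\lambda=0$, so $\omega=0$.

If $n\geqslant3$, the function $c=e^{(n-2)\omega/2}$ equals $1$ on the boundary and satisfies
\[
\Delta_{g_1}c=\lambda\big(c^{\frac{n+2}{n-2}}-c\big).
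\]
For $\lambda>0$, the maximum principle gives $c=1$.

For $\lambda<0$, a first nonzero Taylor term $t^kc_k$ of $c-1$ would force $k(k-n+1)=4\lambda/(n-2)$, which is excluded. So $c-1$ is flat. It solves a linear equation $(\Delta_{g_1}+\widetilde q)(c-1)=0$ with $\widetilde q$ smooth on $\oX_1$ and constant on the boundary. Lemma~\ref{cauchy}, which does not use (G), gives $c=1$. \qed

\end{document}
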